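# The classical limit of the time dependent Hartree-Fock equation for all times.

Claude

*Autonomous unpublished manuscript*

## Landau damping without regularity on hyperbolic manifolds.

Our first purpose is to obtain a classical limit which is uniform in time for a confined system of interacting fermions. Amour, Khodja and Nourrigat [AKN] proved that the Wick symbol of a solution to the time dependent Hartree-Fock equation (TDHF) approaches a solution to the Vlasov equation in $L^1$ on bounded time intervals. They also showed that this convergence is not uniform in time, even for free particles. Weak convergence on bounded intervals is due to Lions and Paul [LP] and, starting from the $N$-body Schrödinger equation, to [NS] and [Sp]. Rates are found in [BPS], [GP] and [LS]. Their constants grow at least exponentially, so that they give nothing after a multiple of $|\log h|$, the Ehrenfest time (see [BR]). The results uniform in time that we know of, such as [Sm], are set in the whole space and rely on dispersion.

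We work on a compact hyperbolic manifold of dimension at least three, with a smooth interaction which is weak but independent of $h$. We prove that the Vlasov equation gives the correct density, in quadratic mean over $[0,T]$, uniformly in $T>0$. This holds for (TDHF) and for the Schrödinger dynamics of $N$ fermions. We also prove that every eigenstate of the interacting $N$-body Hamiltonian with bounded energy per particle is macroscopically homogeneous and isotropic. These results are stated in section 2.

Our second purpose is the theorem on which they rest. It says that nonlinear Landau damping holds in this geometry for all bounded data of finite energy, with an estimate involving no derivative of the data. Regularity is essential on the torus ([MV], [LZ]), and section 3 shows that the theorem is false there. The closest earlier work is that of Han-Kwan and Rivière [HR]. They prove exponential damping on any manifold with an Anosov geodesic flow, for small regular data supported away from the zero section. Such hypotheses cannot be checked for a quantum state at an arbitrary time. The Pauli principle and the energy bound, on the contrary, hold at all times, and we use nothing else.

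The main tool is a smoothing inequality, in the spirit of Kato [K], for the Liouville equation in an arbitrary small time dependent potential (sections 4 and 5). It is a quantitative form of Hopf's argument [Ho]. The use of perturbed unstable directions comes from linear response theory ([R], [Do]), and the use of the entropy inequality from [GPV]. The passage from bounded time windows to all times follows the idea of the quantum ergodicity theorem ([Sh], [Z], [CdV]). The theorems are proved in sections 6 and 7. Section 8 shows that the average in time cannot be removed.

## 1. Statement of the result: the case of the Vlasov equation.

Let $M$ be a compact, connected, oriented manifold without boundary, of curvature $-1$ and dimension $n\ge3$. The interaction is a real symmetric function $w\in C^\infty(M\times M)$ such that

$$\int_M w(x,x')\,dx'=0\qquad (x\in M).\tag{1.1}$$

Any interaction obtained by periodizing a function of the distance satisfies (1.1) after a constant is subtracted. Its sign plays no role.

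We write $\{p,a\}=\partial_\xi p\cdot\partial_xa-\partial_xp\cdot\partial_\xi a$ and $\langle a,f\rangle=\int_{T^*M}af\,dx\,d\xi$. The Vlasov equation is

$$\partial_tf+\{\tfrac12|\xi|^2+V_f,f\}=0,\qquad V_f(x)=\int_{T^*M}w(x,x')f(x',\xi')\,dx'd\xi'.\tag{1.2}$$

An *admissible solution* on an interval $I\ni0$ is a distributional solution, weak-$*$ continuous from $I$ into $L^\infty$, such that

$$0\le f(t)\le1,\qquad \int f(t)\le1,\qquad \int f(0)=1,\qquad E:=\int|\xi|^2f(0)<\infty .$$

Since $V_f$ is bounded with all its derivatives in $x$, such a solution is transported by the Hamiltonian flow of $\frac12|\xi|^2+V_{f(t)}$. Its mass and total energy are therefore conserved, and

$$\int|\xi|^2f(t)\le E+2\|w\|_\infty.\tag{1.3}$$

Our observables are the real functions in $\mathcal A=C^\infty(M)+C_c^\infty(T^*M)$. We call $a\in\mathcal A$ *balanced* if its Liouville average over every shell $\{|\xi|=r\}$, $r>0$, is zero. A function of $x$ with mean zero is balanced, and so is a function which is odd in $\xi$. We denote by $\|a\|_k$ the $C^k$ norm of $a$ as a function of $(x,\xi/|\xi|,\log|\xi|)\in S^*M\times\mathbb R$. It is finite for all $a\in\mathcal A$.

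**Theorem 1.1.** *There exist $k$, $\varepsilon_0>0$ and $C$, depending only on $M$, with the following property. If*

$$\|w\|_{C^k}\le\varepsilon_0,\tag{1.4}$$

*then every admissible solution and every balanced $a$ satisfy*

$$\int_I|\langle a,f(t)\rangle|^2\,dt\le C\|a\|_k^2\,(1+E).\tag{1.5}$$

*If $I=\mathbb R$ then, as $t\to\pm\infty$, the potential $V_{f(t)}$ tends to $0$ in $C^\infty(M)$ and $f(t)$ converges weakly in $L^1$ to a function $f_\pm(|\xi|)$.*

The datum need not be close to an equilibrium, and $\varepsilon_0$ does not depend on its energy.

## 2. Statement of the result: the case of the time dependent Hartree-Fock equation and of $N$ fermions.

We assume (1.4) throughout this section. Let $Op_h$ be a semiclassical quantization on $M$ which is self-adjoint on real symbols and sends functions of $x$ to multiplication operators (see [Zw]). The equation (TDHF) is

$$ih\,\partial_t\rho=\big[-\tfrac{h^2}2\Delta+V_\rho-K_\rho,\ \rho\big],\qquad V_\rho(x)={\rm Tr}\big(w(x,\cdot)\rho\big).\tag{2.1}$$

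The exchange operator $K_\rho$ has kernel $w(x,x')\rho(x,x')$. Everything below remains true if it is omitted, as it is in [AKN]. Let $\mathcal S_h(E)$ be the set of solutions on $\mathbb R$ such that, for all $t$,

$$0\le\rho(t)\le(2\pi h)^n,\qquad{\rm Tr}\,\rho(t)=1,\qquad{\rm Tr}\big(-h^2\Delta\,\rho(t)\big)\le E.\tag{2.2}$$

The first condition is the Pauli principle. By the conservation laws, (2.2) only has to be assumed at $t=0$, up to a bounded change of $E$. Slater determinants are allowed, and nothing is assumed on commutators.

**Theorem 2.1.** *There is $C$, depending only on $M$, such that for all balanced $a$ and all $E,T>0$,*

$$\limsup_{h\to0}\ \sup_{\rho\in\mathcal S_h(E)}\ \sup_{t_0\in\mathbb R}\ \int_{t_0}^{t_0+T}\big|{\rm Tr}\big(Op_h(a)\rho(t)\big)\big|^2dt\le C\|a\|_k^2(1+E).$$

We now turn to $N$ fermions. We set $N=(2\pi h)^{-n}$ and define, on the antisymmetric functions in $L^2(M^N)$,

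$$H_N=-\frac{h^2}2\sum_{j}\Delta_j+\frac1N\sum_{i<j}w(x_i,x_j),\qquad \widehat a=\frac1N\sum_jOp_h(a)_j .$$

Let $\mathcal S_N(E)$ be the set of density matrices $\Gamma$ on this space with ${\rm Tr}(H_N\Gamma)\le EN$. We write $\Gamma(t)=e^{-itH_N/h}\,\Gamma\,e^{itH_N/h}$.

**Theorem 2.2.** *There is $C$, depending only on $M$, such that for all balanced $a$ and all $E,T>0$,*

$$\limsup_{N\to\infty}\ \sup_{\Gamma\in\mathcal S_N(E)}\ \sup_{t_0\in\mathbb R}\ \int_{t_0}^{t_0+T}{\rm Tr}\big(\widehat a^{\,2}\,\Gamma(t)\big)\,dt\le C\|a\|_k^2(1+E).$$

Thus every state of the gas is close to homogeneous and isotropic at most times of every long time interval.

To compare with the classical evolution, let $f_0$ be compactly supported, with $0\le f_0\le1$ and $\int f_0=1$. The velocities then remain bounded on bounded time intervals, and (1.2) has a unique admissible solution $f$ with datum $f_0$ by Dobrushin's argument [D].

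**Corollary 2.3.** *Let $a\in\mathcal A$ be either balanced or a function of $x$ alone.*

*a) If $\rho_h\in\mathcal S_h(E)$ and ${\rm Tr}(Op_h(b)\rho_h(0))\to\langle b,f_0\rangle$ for all $b\in\mathcal A$, then*

$$\lim_{h\to0}\ \sup_{T>0}\ \frac1T\int_0^T\big|{\rm Tr}\big(Op_h(a)\rho_h(t)\big)-\langle a,f(t)\rangle\big|^2dt=0.$$

*b) If $\Gamma_N\in\mathcal S_N(E)$ and ${\rm Tr}\big((\widehat b-\langle b,f_0\rangle)^2\Gamma_N\big)\to0$ for all $b\in\mathcal A$, then*

$$\lim_{N\to\infty}\ \sup_{T>0}\ \frac1T\int_0^T{\rm Tr}\big((\widehat a-\langle a,f(t)\rangle)^2\,\Gamma_N(t)\big)\,dt=0.$$

**Corollary 2.4.** *For all balanced $a$ and all $E>0$,*

$$\lim_{N\to\infty}\ \sup\big\{\|\widehat a\,\Psi\|\ :\ \|\Psi\|=1,\ H_N\Psi=e\Psi,\ e\le EN\big\}=0.$$

No eigenstate is excepted. This is a macroscopic form of eigenstate thermalization for balanced observables. See [ST] for a result in this direction for free fermions.

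We make no claim on the distribution of $|\xi|$ for the quantum systems at long times. For $N$ particles it is expected to be modified by collisions. Variable curvature, dimension two and singular interactions are not covered.

## 3. A counter-example.

**Proposition 3.1.** *On the flat torus $(\mathbb R/2\pi\mathbb Z)^n$, let $w=\varepsilon\cos(x_1-x_1')$ with $0<\varepsilon<1/4$. Then (1.2) has a stationary admissible solution with $V_f\ne0$.*

*Proof.* We construct a wave of the type of [BGK]. For $0<m\le1/4$, let $f_m$ be the uniform probability density on the set

$$m\le\tfrac12\xi_1^2+m\cos x_1\le1,\qquad|\xi_2|,\dots,|\xi_n|\le1.$$

This set has volume greater than $1$, so that $f_m\le1$. It is invariant under the flow in the potential $m\cos x_1$. The spatial density of $f_m$ is proportional to $\sqrt{1-m\cos x_1}-\sqrt{m(1-\cos x_1)}$.

Hence $V_{f_m}=\varepsilon J(m)\cos x_1$, where $J(m)=\langle\cos x_1,f_m\rangle$ is continuous, $|J|\le1$, and $J(m)\sim c\sqrt m$ with $c>0$ as $m\to0$. The equation $m=\varepsilon J(m)$ therefore has a solution in $(0,1/4)$. $\square$

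## 4. Unstable vector fields in a time dependent potential.

In sections 4 and 5, $V$ is a given real potential, continuous from $[0,T]$ into $C^\infty(M)$. We set $\delta(t)=\|V(t)\|_{C^4}$, the norm being chosen so that $|\nabla V|\le\delta$. No constant depends on $T$.

Let $\mathcal F$ be the bundle of oriented orthonormal frames $(x,e_0,\dots,e_{n-1})$. It is a compact connected quotient of $SO_0(n,1)$. Let $X_a$ generate parallel transport in the direction $e_a$, and let $J_{ab}$ generate the rotation of $e_a$ towards $e_b$. For $1\le i,j\le n-1$ we set $U_i^\pm=X_i\pm J_{0i}$. Then

$$[X_0,U_i^\pm]=\mp U_i^\pm,\qquad[X_0,J_{ij}]=0.\tag{4.1}$$

The fields $X_0$, $J_{ij}$ ($i<j$) and $U_i^\pm$ form a basis of $T\mathcal F$ and preserve the Haar measure. The brackets $[U_i^+,U_j^-]$ span the same space as $X_0$ and the $J_{ij}$.

We lift functions on $T^*M$ to $\mathcal N=\mathcal F\times(0,\infty)$ by setting $\xi=re_0$. We give $\mathcal N$ the measure $\mu$, proportional to $r^{n-1}dr$ times the Haar measure, which projects to $dx\,d\xi$. Newton's equation lifts to the vector field

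$$L_t=rX_0+\frac1r\Big(\sum_iF_iJ_{0i}+F_0\,r\partial_r\Big),\qquad F_a=-dV(t,x)e_a.$$

Since $J_{0i}F_i=-F_0$, this field preserves $\mu$. The trajectories meeting $\xi=0$ form a null set, which we discard. We write $D=\partial_t+L_t$ and, along a trajectory,

$$\kappa=\frac\delta r,\qquad\ell(u,t)=\int_u^tr .$$

Hyperbolicity is lost for slow particles, so we introduce a threshold for the speed. Let $\eta\in(0,1/32]$ be a constant, which is fixed in lemma 4.2. We assume

$$\delta(t)\le\delta_0:=(1+\eta^{-1})^{-1},\tag{4.2}$$

and we define $r_*$ by

$$\dot r_*=(1+\eta^{-1})\,\delta-r_*^2,\qquad r_*(0)=1.$$

Then $0<r_*\le1$. Multiplying the equation by $r_*^2$ and integrating, we obtain

$$\int_0^Tr_*^4\,dt\le1+\delta_0^{-2}\int_0^T\delta^2\,dt.\tag{4.3}$$

Let $\beta$ be smooth with $0\le\beta\le4$, equal to $0$ on $[0,1/4]$ and to $4$ on $[1/2,\infty)$. We set

$$y=\frac{r_*}r,\qquad\lambda=r\beta(y),\qquad\Lambda(s,t)=\int_s^t\lambda,\qquad k_R(u)=\frac{R}{(1+Ru)^{2}}\,1_{u\ge0},$$

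where $\Lambda$ is computed along trajectories. Note that $\int k_R=1$. In convolutions, functions on $[0,T]$ are extended by $0$.

**Lemma 4.1.** *The following holds along any trajectory.*

*a) If $y\le1$ on $[u,t]$, then $\int_u^t\kappa\le\eta(1+\ell(u,t))$.*

*b) If moreover $r(t)\ge R$, then*
$$r(u)^{-1}\le2R^{-1}e^{\eta\ell(u,t)},\qquad e^{-\ell(u,t)/8}\le CR^{-1}k_R(t-u).$$

*c) If $y(t)\le1/2$ and $\Lambda(s,t)\le1$, then $y<1$ on $[s,t]$.*

*Proof.* We have $|\dot r|\le\delta$ and $\dot y=(1+\eta^{-1})\kappa-y^2r-y\dot r/r$. Therefore

$$\dot y\ge\eta^{-1}\kappa-r\qquad\text{when }y\le1.\tag{4.4}$$

Integration gives a). Since $|\frac d{dt}\log r|\le\kappa$, point a) gives the first inequality in b). It implies $R(t-u)\le2\ell e^{\eta\ell}$ with $\ell=\ell(u,t)$, and the second inequality follows because $\eta\le1/32$.

Finally, by (4.4), a trajectory along which $y$ goes from $1$ to $1/2$ covers a length at least $1/2$ in the region $1/2\le y\le1$. This contributes at least $2$ to $\Lambda$, which proves c). $\square$

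For $s\in[0,T]$, let $\Omega_s$ be the set of $(t,z)\in[s,T]\times\mathcal N$ whose backward trajectory satisfies $y<1$ on $[s,t]$. It is relatively open. On $\Omega_s$ we regard $\Lambda=\Lambda(s,t)$ as a function of $(t,z)$, and we set

$$\bar\kappa=\int_s^te^{-\ell(u,t)/4}\kappa(u)\,du .$$

Cutting the trajectory into pieces of unit length, we see from lemma 4.1 that

$$\bar\kappa\le C\eta,\qquad\text{and}\qquad\bar\kappa\le CR^{-2}(k_R*\delta)(t)\quad\text{if }r(t)\ge R.\tag{4.5}$$

Let $U$ be the column of the fields $U_i^+$. Let $S$ be the column of the fields $X_0$, $J_{ij}$, $U_i^-$ and $\frac1{10}r\partial_r$.

**Lemma 4.2.** *If $\eta$ is small enough, depending only on $M$, there is a matrix function $\Theta$ on $\Omega_s$, vanishing at $t=s$, such that the vector fields $Y=U+\Theta S$ and their divergences $q_i={\rm div}_\mu Y_i$ satisfy*

$$|\Theta|+|Y\Theta|+|Y^2\Theta|+|q|+|Yq|+|Y\Lambda|+|Y^2\Lambda|\le C\bar\kappa.\tag{4.6}$$

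*Moreover, for every function $P$ and along every trajectory in $\Omega_s$,*

$$|YP|(t)\le Ce^{-\ell(s,t)/2}|YP|(s)+C\int_s^te^{-\ell(u,t)/2}|YDP|(u)\,du.\tag{4.7}$$

Here $YP$ and $Y^2P$ denote the arrays $(Y_iP)$ and $(Y_iY_jP)$, and all norms are Euclidean.

*Proof.* By (4.1) we can write

$$[D,U]=-(r+\alpha_1)U-\alpha_2S,\qquad[D,S]=-\alpha_3U-(rQ+\alpha_4)S.$$

The matrices $\alpha_j$ come from the force term in $L_t$. They are $O(\kappa)$, together with their derivatives of order at most $2$ along $U$ and $S$. The matrix $Q$ is constant. Its nonzero entries are $-1$ on the diagonal for the fields $U_i^-$, and one entry $1/10$ coming from $[rX_0,\frac1{10}r\partial_r]=-\frac r{10}X_0$. Hence $Qv\cdot v\le|v|^2/10$.

We set $A=r+\alpha_1+\Theta\alpha_3$ and define $\Theta$ along trajectories by the Riccati equation

$$D\Theta=\alpha_2+\Theta(rQ+\alpha_4)-A\Theta.\tag{4.8}$$

It is chosen so that $[D,Y]=-AY$, that is,

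$$D(Y_iP)=Y_iDP-\sum_jA_{ij}Y_jP.\tag{4.9}$$

As long as $|\Theta|\le1$, equation (4.8) gives $D|\Theta|\le-\frac9{10}r|\Theta|+C\kappa$, hence $|\Theta|\le C\bar\kappa$. By (4.5) this is less than $1$ when $\eta$ is small. Thus $\Theta$ is defined on all of $\Omega_s$, it is smooth in $z$, and $A=r+O(\kappa)$.

For a given $C$ and $\eta$ small, lemma 4.1 a) gives

$$\exp\Big(-\int_u^t\big(\tfrac9{10}r-C\kappa\big)\Big)\le2e^{-\ell(u,t)/2}.$$

Together with (4.9), this proves (4.7). Since $\bar\kappa(u)\le e^{\ell(u,t)/4}\bar\kappa(t)$, it also proves the following rule: if an array $P$ vanishes at $t=s$ and

$$D|P|\le-\big(\tfrac9{10}r-C\kappa\big)|P|+C(\kappa+r\bar\kappa),\tag{4.10}$$

then $|P|\le C'\bar\kappa$. We apply this rule six times, with constants which remain bounded as $\eta$ decreases.

The fields $U_i^+$ annihilate functions of $r$, so that $|Yr|\le r|\Theta|$ and $|Y^2r|\le Cr(|\Theta|+|Y\Theta|)$. Let us differentiate (4.8) by means of (4.9). The terms containing $Y\Theta$ are $-r(Y\Theta)(2-Q)+O(\kappa|Y\Theta|)$, and the other terms are $O(\kappa+r\bar\kappa)$. Thus $Y\Theta$ satisfies (4.10), and then $|YA|\le C(\kappa+r\bar\kappa)$. A second differentiation gives

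$$D(Y^2\Theta)=-r(Y^2\Theta)(3-Q)+O(\kappa|Y^2\Theta|)+O(\kappa+r\bar\kappa).$$

Thus $Y^2\Theta$ satisfies (4.10), and $|Y^2A|\le C(\kappa+r\bar\kappa)$.

Since $L_t$ is divergence free, the divergence of the identity $[D,Y]=-AY$ is

$$Dq_i=-\sum_jA_{ij}q_j-\sum_jY_jA_{ij},$$

and $q=0$ at $t=s$. Hence $q$ satisfies (4.10), and so does $Yq$ by (4.9).

Finally, $D\Lambda=\lambda$ depends only on $(t,r)$, and $|(r\partial_r)^j\lambda|\le Cr$ for $j\le2$. Therefore $|Y\lambda|+|Y^2\lambda|\le Cr\bar\kappa$. By (4.9), $Y\Lambda$ and then $Y^2\Lambda$ satisfy (4.10). $\square$

From now on $\eta$, and hence $\delta_0$, are fixed.

## 5. A smoothing inequality for the Liouville equation.

**Proposition 5.1.** *Let $V$ satisfy (4.2). Let $f(t)$ be transported by the flow of $\frac12|\xi|^2+V(t,x)$, with $0\le f\le1$, $\int f=1$ and $\int|\xi|^2f(t)\le E$ on $[0,T]$. Set*

$$B=1+E+\int_0^T\delta^2\,dt.$$

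*There exist $k_0$ and $C$, depending only on $M$, such that for every balanced $a$,*

$$\|\langle a,f\rangle\|_{L^2(0,T)}\le C\|a\|_{k_0}B^{1/2}.\tag{5.1}$$

The essential point is that the right-hand side grows only linearly with $\|\delta\|_{L^2}$.

*Proof. First step: reduction to an unstable divergence.* The operator $\mathcal L=\sum_i(U_i^+)^2+(U_i^-)^2$ on $\mathcal F$ satisfies the bracket condition, so it is subelliptic by Hörmander's theorem [Hr]. Its kernel consists of the constants. It is therefore invertible on smooth functions of mean zero, with an inverse bounded in every Sobolev space.

Solving $\mathcal Lb=a$ for each $r$, we obtain

$$a=\sum_iU_i^+(U_i^+b)+\sum_iU_i^-(U_i^-b).$$

The derivatives of $b$ of order at most $3$ along $U$ and $S$ are bounded by $C\|a\|_{k_0}$ for some $k_0$.

The map $(e_0,e_1)\mapsto(-e_0,-e_1)$ preserves $\mu$ and exchanges $U_i^+$ and $U_i^-$ up to signs. The function $f(T-t,x,-\xi)$ satisfies our hypotheses with the potential $V(T-t)$. The second sum is thus treated like the first. It suffices to prove

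$$\|\langle g,f\rangle\|_{L^2(0,T)}\le CB^{1/2},\qquad g=\sum_iU_i^+Z_i,$$

when the $Z_i$ and their derivatives of order at most $2$ along $U$ and $S$ are bounded by $1$. Here the pairing is taken on $(\mathcal N,\mu)$.

*Second step: localization in speed.* Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Since $f\le1$,

$$|\langle(1-\chi(y))g,f\rangle|\le Cr_*^n\le Cr_*^2.$$

By (4.3), this has norm at most $CB^{1/2}$ in $L^2(0,T)$.

Take a smooth dyadic partition $1=\sum_R\zeta_R(r)$, with $R=1,\frac12,\frac14,\dots$. We choose $\zeta_1$ supported in $[1,\infty)$, and $\zeta_R$ supported in $[R,4R]$ for $R<1$. Set $\tilde\zeta_1=1$. For $R<1$, let $\tilde\zeta_R$ be a cutoff in $r/R$, equal to $1$ for $r\le4R$ and to $0$ for $r\ge8R$. The bounds $f\le1$ and $\int f=1$ give

$$\langle\tilde\zeta_R,f(t)\rangle\le CR^n.\tag{5.2}$$

Fix $R$ and set $\sigma(t)=\langle\chi(y)\zeta_R\,g,f(t)\rangle$, so that $|\sigma|\le CR^n$. We shall prove

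$$\|\sigma\|_{L^2(0,T)}\le C\big(R^{(n-1)/2}+R^{n-2}\big)B^{1/2}.\tag{5.3}$$

Since $n\ge3$, these bounds are summable in $R$, and the proposition follows.

*Third step: splitting according to the last passage at low speed.* Let $\varphi_0$ be smooth and nonincreasing, with $\varphi_0(0)=1$ and $\varphi_0=0$ on $[1,\infty)$. For $s>0$ set $\varphi_s=-\varphi_0'$. Let $\psi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Along each trajectory, let $\nu$ be the measure on $[0,T]$ which is the sum of a unit mass at $0$ and of $\lambda(s)\,ds$. Since $\partial_s\Lambda(s,t)=-\lambda(s)$, we have

$$\int_{[0,t]}\varphi_s(\Lambda(s,t))\,d\nu(s)=1,\qquad\int_{[0,t]}\psi(\Lambda(s,t))\,d\nu(s)\le3.\tag{5.4}$$

With the fields $Y_i$ attached to the initial time $s$, we define at time $t\ge s$

$$W_s=\varphi_s(\Lambda)\chi(y)\zeta_R\sum_iZ_iY_i,\qquad G_s={\rm div}_\mu W_s,\qquad m_s=\psi(\Lambda)\tilde\zeta_R .$$

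By lemma 4.1 c), $W_s$ is supported in a closed subset of $\Omega_s$, and we extend it by $0$. On this subset $m_s=1$ and $r\ge R$. From (4.5) and (4.6) we obtain

$$|G_s-\varphi_s(\Lambda)\chi(y)\zeta_R\,g|\le CR^{-2}(k_R*\delta)\,m_s,\tag{5.5}$$

$$|YG_s|+|Ym_s|\le C\quad\text{on }\Omega_s.\tag{5.6}$$

*Fourth step: an exponential inequality.* Let $c$ be a continuous real function on $[0,T]$ with $|c|\le R/C_1$, where $C_1$ is chosen below. Set $\tilde c=R^{-1}k_R*|c|$, so that $\tilde c\le1/C_1$. Define $P_s$ along trajectories by

$$DP_s=c\,G_s-C_1|c|\,\tilde c\,m_s,\qquad P_s=0\ \text{ at }t=s.$$

By (5.6) we have $|YDP_s|\le C|c|$ on $\Omega_s$, with $C$ independent of $C_1$. Then (4.7) and lemma 4.1 b) give $|YP_s|\le C\tilde c$ on the support of $W_s$. We can therefore fix $C_1$, depending only on $M$, such that

$$|W_sP_s|\le C_1\tilde c\,m_s.\tag{5.7}$$

Let $\gamma_s$ be the function which is constant along trajectories and which, at time $s$, equals $\lambda$ if $s>0$ and $e^{-r^2}$ if $s=0$. At time $s$ it depends only on $r$, and $Y=U$. Hence (4.7) gives $Y\gamma_s=0$ on $\Omega_s$.

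We now use the invariance of $\mu$ and integrate by parts. This is allowed because $W_s$ vanishes for $r<R$ and $\gamma_s$ decreases rapidly as $r\to\infty$. By (5.7),

$$\frac d{dt}\int\gamma_se^{P_s}d\mu=\int\gamma_se^{P_s}\big(-c\,W_sP_s-C_1|c|\tilde c\,m_s\big)\,d\mu\le0.$$

Thus $\int\gamma_se^{P_s}d\mu\le\int\gamma_s\,d\mu$ at time $T$.

For $s>0$ we use $fP\le e^P$, which holds since $0\le f\le1$. We obtain

$$\int\gamma_sfP_s(T)\,d\mu\le\int\lambda(s)\,d\mu\le Cr_*(s)^{n+1}\le Cr_*(s)^4,$$

where $n\ge3$ is used again. For $s=0$ we use Young's inequality $fP\le f\log(f/\gamma_0)-f+\gamma_0e^P$. It gives $\int fP_0(T)\,d\mu\le E+C$.

Let us label trajectories by their initial point. Adding these bounds and using (4.3), we find

$$\int f(0)\Big(\int_{[0,T]}P_s(T)\,d\nu(s)\Big)d\mu\le CB.\tag{5.8}$$

*Fifth step: conclusion.* Insert the first identity of (5.4) in the definition of $\sigma$, and replace $\varphi_s(\Lambda)\chi(y)\zeta_Rg$ by $G_s$ using (5.5). By the definition of $P_s$, together with (5.8), the second inequality of (5.4), and (5.2), we obtain

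$$\int_0^Tc\,\sigma\,dt\le CB+CR^n\int_0^T|c|\big(\tilde c+R^{-2}k_R*\delta\big)\,dt .$$

Since $\int k_R=1$, this implies, with norms in $L^2(0,T)$,

$$\int_0^Tc\,\sigma\,dt\le CB+CR^{n-1}\|c\|^2+CR^{n-2}\|c\|\,\|\delta\|.$$

Choose $c=\theta R^{1-n}\sigma$, where $\theta>0$ is small and depends only on $M$. The condition $|c|\le R/C_1$ is satisfied, and the term in $\|c\|^2$ is absorbed by the left-hand side. It remains

$$\|\sigma\|^2\le CR^{n-1}B+CR^{n-2}\|\sigma\|\,\|\delta\|,$$

which gives (5.3). $\square$

## 6. Proof of theorem 1.1.

Let $(u_m)_{m\ge1}$ be a real orthonormal eigenbasis of the Laplacian in the orthogonal complement of the constants. The functions $u_m$ are balanced, and their $C^j$ norms grow polynomially in $m$. By (1.1),

$$w=\sum_{m,m'}w_{mm'}\,u_m\otimes u_{m'},\qquad V_{f(t)}=\sum_{m,m'}w_{mm'}\langle u_{m'},f(t)\rangle\,u_m,\tag{6.1}$$

where the coefficients decrease rapidly.

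*First step.* Let $I'$ be a compact subinterval of $I$, and set $\delta(t)=\|V_{f(t)}\|_{C^4}$. If $\varepsilon_0$ is small, (4.2) holds. Using (1.3), we apply proposition 5.1 on $I'$ to each $u_{m'}$. For $k$ large enough we obtain

$$\|\delta\|_{L^2(I')}\le C\|w\|_{C^k}\big(1+E+\|\delta\|_{L^2(I')}^2\big)^{1/2}.$$

The left-hand side is finite. If $\varepsilon_0$ is small, it follows that $\|\delta\|^2_{L^2(I')}\le1+E$. Proposition 5.1 now gives (1.5) on $I'$, with a constant independent of $I'$, and hence on $I$.

*Second step.* Suppose $I=\mathbb R$. If $a\in C_c^\infty(T^*M\setminus0)$ is balanced, then $\langle a,f(t)\rangle$ is Lipschitz and square integrable, so it tends to $0$. If $a\in C_c^\infty(T^*M\setminus0)$ depends only on $|\xi|$, then

$$\frac d{dt}\langle a,f\rangle=\sum_{m,m'}w_{mm'}\langle u_{m'},f\rangle\,\langle\{u_m,a\},f\rangle .$$

The function $\{u_m,a\}$ is odd in $\xi$, hence balanced. By (1.5) and the Cauchy-Schwarz inequality, this derivative is integrable on $\mathbb R$. Thus $\langle a,f(t)\rangle$ has limits as $t\to\pm\infty$.

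Every element of $C_c^\infty(T^*M\setminus0)$ is a sum of functions of these two kinds. The bounds $0\le f\le1$ and (1.3) make the family $f(t)$ weakly relatively compact in $L^1$. It therefore converges weakly, and its limits depend only on $|\xi|$. By (6.1), $V_{f(t)}\to0$ in $C^\infty(M)$. $\square$

## 7. Proof of theorems 2.1 and 2.2.

The sets $\mathcal S_h(E)$ and $\mathcal S_N(E)$ are invariant under time translation, so we may take $t_0=0$. We fix $T$ and consider a sequence of states realizing the upper limit. We use the standard properties of semiclassical measures ([LP], [Zw]).

*Proof of theorem 2.1.* By (2.2),

$$\|K_\rho\|\le\|w\|_\infty\|\rho\|_{HS}\le\|w\|_\infty(2\pi h)^{n/2}=O(h^{3/2}).$$

Hence, for $b\in C_c^\infty(T^*M)$,

$$\frac d{dt}{\rm Tr}\big(Op_h(b)\rho\big)={\rm Tr}\big(Op_h(\{\tfrac12|\xi|^2+V_\rho,b\})\rho\big)+O(h^{1/2}).\tag{7.1}$$

These traces are thus equicontinuous in $t$. Along a subsequence, $\rho(t)$ has a semiclassical measure $f(t)$ for every $t\in[0,T]$.

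The kinetic energy bound prevents any loss of mass. So $f(t)$ is a probability measure with $\int|\xi|^2f(t)\le E$, and ${\rm Tr}(Op_h(b)\rho(t))\to\langle b,f(t)\rangle$ uniformly on $[0,T]$ for all $b\in\mathcal A$. For real $b\in C_c^\infty$, the Pauli principle gives

$$\langle b^2,f(t)\rangle\le\lim\,(2\pi h)^n\|Op_h(b)\|_{HS}^2=\int b^2,$$

so that $f(t)\le1$. Passing to the limit in (7.1), we see that $f$ is an admissible solution. The theorem follows from (1.5). $\square$

*Proof of theorem 2.2. First step.* By (6.1), the interaction in $H_N$ equals

$$\frac N2\sum_{m,m'}w_{mm'}\,\widehat u_m\widehat u_{m'}-\frac1{2N}\sum_jw(x_j,x_j).$$

For $b\in C_c^\infty(T^*M)$ we therefore have, in operator norm,

$$\frac ih[H_N,\widehat b\,]=\widehat{\{\tfrac12|\xi|^2,b\}}+\sum_{m,m'}w_{mm'}\,\widehat u_{m'}\,\widehat{\{u_m,b\}}+O(h).\tag{7.2}$$

Hence the moments ${\rm Tr}(\widehat b_1\cdots\widehat b_p\,\Gamma(t))$ are equicontinuous in $t$. Up to $O(1/N)$, they are the expectations of $Op_h(b_1)\otimes\dots\otimes Op_h(b_p)$ in the $p$-particle reduced density matrix.

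Along a subsequence, these reduced density matrices have semiclassical measures for all $p$ and all $t\in[0,T]$. The kinetic energy per particle is bounded, so these are symmetric and consistent probability measures. The Hewitt-Savage theorem [HS] says that such a family is a mixture of product measures. There is thus a probability measure $\Pi_t$ on the probability measures of $T^*M$ such that

$${\rm Tr}\big(\widehat b_1\cdots\widehat b_p\,\Gamma(t)\big)\longrightarrow\int\prod_i\langle b_i,f\rangle\,d\Pi_t(f)\qquad(b_i\in\mathcal A).\tag{7.3}$$

Moreover $\int\langle|\xi|^2,f\rangle\,d\Pi_t\le2E+\|w\|_\infty$.

*Second step.* We show, as in [FLS], that the Pauli principle passes to the limit. On antisymmetric functions, $\sum_jK_j\le{\rm Tr}\,K$ for every one-particle operator $K\ge0$. Taking $K=Op_h(b)^2$ with $b\in C_c^\infty$ real, we obtain $\|\widehat{b^2}\|\le\int b^2+o(1)$. By (7.3),

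$$\int\langle b^2,f\rangle^p\,d\Pi_t\le\Big(\int b^2\Big)^p\qquad\text{for all }p.$$

Letting $p\to\infty$ and using countably many $b$, we see that $\Pi_t$ is carried by the weak-$*$ compact set

$$\mathcal K=\Big\{f:\ 0\le f\le1,\ \int f\le1\Big\}.$$

*Third step.* Choose a countable dense family $(b_i)$ in $C_c^\infty(T^*M)$. The coordinates $\langle b_i,f\rangle$ embed $\mathcal K$ as a compact subset of $\mathbb R^{\mathbb N}$. Consider the Borel vector field whose components are $\langle\{\frac12|\xi|^2+V_f,b_i\},f\rangle$ on $\mathcal K$ and $0$ elsewhere. Each component is bounded.

By (7.2) and (7.3), $\Pi_t$ is weakly continuous and satisfies the continuity equation for this field when tested against polynomials. By approximation, the same holds for smooth functions of finitely many coordinates.

We now apply the superposition principle in $\mathbb R^{\mathbb N}$ ([AT], theorem 7.1). It states that a weakly continuous solution of such an equation, for a Borel field with integrable components, is the family of time marginals of a probability measure carried by the integral curves of the field.

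Almost every one of these curves lies in $\mathcal K$ at rational times, hence at all times. It starts from a probability density of finite kinetic energy, so it is an admissible solution of (1.2) on $[0,T]$. We apply (1.5) to each curve and integrate. Since (1.5) is affine in the energy, we obtain

$$\int_0^T\!\!\int\langle a,f\rangle^2\,d\Pi_t(f)\,dt\le C\|a\|_k^2\big(1+2E+\|w\|_\infty\big).$$

By (7.3) and dominated convergence, the left-hand side is the limit to be estimated. $\square$

*Proof of the corollaries.* For an eigenstate $\Psi$, the integral in theorem 2.2 equals $T\|\widehat a\Psi\|^2$. Letting $T\to\infty$ after $N\to\infty$ proves corollary 2.4.

In corollary 2.3 we may assume that $a$ is balanced, since constants do not contribute. Fix $T_0>0$. By uniqueness of the solution with datum $f_0$, the limit found in the proof of theorem 2.1 is $f(t)$. Likewise, in case b), $\Pi_t$ is the unit mass at $f(t)$. The integrands therefore tend to $0$ uniformly on $[0,T_0]$, which settles the values $T\le T_0$.

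For $T\ge T_0$, cover $[0,T]$ by at most $2T/T_0$ intervals of length $T_0$. Theorem 2.1 or 2.2, together with (1.5), bounds the upper limit of the supremum over these $T$ by $C\|a\|_k^2(1+E)/T_0$. It remains to let $T_0\to\infty$. $\square$

## 8. The analogue of Ehrenfest's time.

Corollary 2.3 says that, in quadratic mean, the classical description of the density never breaks down. This is no longer true if the mean is replaced by a supremum in time.

**Proposition 8.1.** *Under the hypotheses of corollary 2.3 b), for every balanced $a$,*

$$\liminf_{N\to\infty}\ \limsup_{t\to\infty}\ \big|{\rm Tr}\big(\widehat a\,\Gamma_N(t)\big)-\langle a,f(t)\rangle\big|\ge|\langle a,f_0\rangle|.$$

*Proof.* The spectrum of $H_N$ is discrete, so $t\mapsto{\rm Tr}(\widehat a\,\Gamma_N(t))$ is almost periodic. It returns arbitrarily close to its initial value at arbitrarily large times. This initial value tends to $\langle a,f_0\rangle$ as $N\to\infty$, whereas $\langle a,f(t)\rangle\to0$ by theorem 1.1. $\square$

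The same argument applies to (TDHF) when $w=0$. Quantum recurrences therefore do occur, and theorems 2.1 and 2.2 show that, as $h\to0$, they occupy a vanishing fraction of every long time interval.
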